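# The large weights do not determine the fluctuations in heavy-tailed last passage percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider paths that collect the weights of a Poisson cloud and pay their kinetic energy, the weights having intensity $\alpha w^{-\alpha-1}dw$. For $\alpha>2$ the optimal value is infinite, and Berger and Torri asked for a recentered version of it in which the small weights are cancelled out. We show that for $7/2<\alpha<5$ they cannot be cancelled. If the weights below $\delta$ are discarded, the centered optimal values are tight as $\delta\downarrow0$. However, resampling only the weights in $(\delta,2\delta]$ changes the value by order one with probability bounded below. Hence no limit point is a function of the cloud.

## 1. Introduction

Growth models driven by heavy-tailed noise are expected to leave the KPZ universality class, because a few very large weights take control of the fluctuations. We examine this picture for a continuum model. Let $\mathcal P$ be a Poisson process of points $z=(s,y,w)$ (time, position, weight) with intensity $dz=ds\,dy\,\nu(dw)$, where $\nu(dw)=\alpha w^{-\alpha-1}dw$ on $(0,\infty)$. For $\delta>0$ set
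$$\mathcal T^\delta=\sup_\pi\Big\{\sum_{(s,y,w)\in\mathcal P:\ \pi(s)=y,\ w>\delta}w-\frac12\int_0^1\pi'(s)^2ds\Big\},\tag{1.1}$$
the supremum being over piecewise linear paths with $\pi(0)=\pi(1)=0$. We write $\mathcal T_*^\delta$ when $\pi(1)$ is left free.

By scaling, (1.1) is also the problem on a time interval of length $t$ with Pareto weights placed at unit density. The optimal value of that problem has the law of $t^\chi\mathcal T^\delta$, where
$$\chi=\frac3{2\alpha-1},\qquad\delta=t^{-\chi}.$$
This is the Burgers equation with Poisson forcing of [1], with heavy-tailed kicks.

A Flory argument going back to Zhang and Krug [17, 15, 5, 12] predicts that $\chi$ is the fluctuation exponent for $2<\alpha<5$. Its premise is that the largest accessible weights dictate the fluctuations. For $\alpha<2$ the premise is a theorem. Hambly and Martin [13] showed that lattice passage times converge to a functional of the Poisson process of large weights. Berger and Torri [4], proving a conjecture of Dey and Zygouras [9], showed for $1/2<\alpha<2$ that $\mathcal T_*^0$ is finite and is the limit of the free energy of weakly coupled polymers. The growth rate at $\alpha=2$ was found in [10, 2], while the range $2<\alpha<5$ is described in [10] as wide open.

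In this range $\mathcal T^0_*=\infty$. In the subsection of [4] entitled "Toward the case $\alpha\in(2,5)$", Berger and Torri pose the problem of making sense of a recentered variational problem, in which the contribution of the small weights has been removed.

We show that for $7/2<\alpha<5$ no recentering of (1.1) produces a functional of $\mathcal P$ (Theorem 9). The scale is not the obstruction, since the centered values are tight. The obstruction is that a change in the smallest weights travels up through all scales and reaches the top with size of order one. So the large weights fix the size of the fluctuations, but not their value.

The threshold has a simple heuristic explanation. If the optimal path were pinned by the large weights at $K$ places, independent errors in its $K$ pieces would add up with a factor $K^{1/2}$, whereas the natural scale grows by $K^\chi$. Relative errors therefore grow when $\chi<1/2$, that is, when $\alpha>7/2$. This comparison is familiar from disorder chaos [6, 7], and the conclusion is reminiscent of the black noise property of the directed landscape [14].

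To prove it we need fluctuation bounds that lose nothing as $\delta\downarrow0$, not even a logarithm. Part of their proof parallels an idea that Dai Pra and Pigato [8] used for volatility processes with heavy-tailed jumps and superlinear mean reversion. They compute moments of increments by isolating one jump, finding how long it lasts, and integrating over its size. The integral splits at the size whose lifetime equals the observation window. Lemmas 6 and 7 and formula (2.9) carry out a similar computation for (1.1). An analogue of the superlinear reversion is here the equation $V'=-V^2$, solved by the curvature $1/u$ of the kinetic cost over a time $u$. It ignores the size of the weights, so a cheap detour fits between two large weights however large they are (Lemma 5).

The reduction to one jump is a Poisson analogue of the Gaussian integration by parts of Gu and Quastel [11]. Multiscale arguments based on a continuous symmetry also appear in first passage percolation [3]. The link between variance and overlap follows Chatterjee [7].

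We do not prove that the limit law is unique, and we do not treat lattice models. We make no claim about recentering for $\alpha\le7/2$ or $\alpha\ge5$.

Section 2 establishes the fluctuation bounds. Section 3 states and proves the main theorem.

## 2. Fluctuations on the Flory scale

In this section $2<\alpha<5$ and $b=1/\chi\in(1,3)$, so that $\alpha=(3b+1)/2$. We write $\omega\pm z$ for a configuration with a point added or removed. We use the Mecke formula $\mathbb E\sum_{z\in\omega}f(z,\omega)=\int\mathbb Ef(z,\omega+z)dz$ and its version for pairs [16, Chapter 4].

Fix $\delta$. The model of *level* $r$ keeps the points with weight in $(\delta,r]$. A *path* is a finite sequence of points of the plane with increasing times, identified with its polygonal line. Its *value* is the total weight at its interior vertices minus the sum of the costs
$$e(p,p')=\frac{(y'-y)^2}{2(s'-s)},\qquad p=(s,y),\ p'=(s',y'),$$
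of its segments. Vertices of weight zero are allowed.

Let $T_r(p,p')$ be the largest value of a path from $p$ to $p'$. A maximizer is a *geodesic*, and the segment $pp'$ is its *chord*. Distances are measured at equal times. Put
$$T_r^\circ=T_r+e\ge0,\qquad O=(0,0),\qquad T_r(t)=T_r(O,(t,0)).$$
When the level is not indicated it is $1$.

Translations and shears $(s,y)\mapsto(s,y+as)$ preserve the law of the field $T_r^\circ$. The scaling $(s,y,w)\mapsto(\lambda^bs,\lambda^{(1+b)/2}y,\lambda w)$ preserves the law of $\mathcal P$ and multiplies values by $\lambda$. If $q$ is at distance $d$ from a chord $pp'$ of duration $u$, then
$$2d^2/u\le e(p,q)+e(q,p')-e(p,p')\le 9d^2/(4u),\tag{2.1}$$
where the upper bound requires $q$ to be in the middle third of the time interval.

We start with a crude bound that depends on $\delta$. Let
$$X=1+\sup_{Y\ge1}Y^{-1}\sum(1\vee w),$$
the sum being over the points of the model in $[0,1]\times[-Y,Y]$. By the maximal inequalities for averages, $X$ is finite, $\mathbb P(X>C\delta^{-\alpha})\le1/2$ for $\delta\le1$, and at level $1$ it has an exponential tail.

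**Lemma 1.** *Let $p,p'\in[0,1]\times[-L,L]$, with $L\ge1$. A path from $p$ to $p'$ of value at least $-e(p,p')-L$ stays within $L\vee X$ of its chord. In particular, geodesics exist.*

*Proof.* If $d$ is the largest distance, (2.1) gives $2d^2\le(X-1)(L+d)+L\le X(L+d)$. Thus $d\ge L$ implies $d\le X$. ∎

Since $\alpha-2<b$, every sufficiently large $\gamma$ satisfies
$$\gamma\ge60,\qquad\gamma(1-\kappa)\ge30,\qquad\text{where }\ \beta=b-6/\gamma,\quad\kappa=(\alpha-2)/\beta.$$
Fix such a $\gamma$ and put
$$S_n(r,t)=r\,n^{10}(1+n^\gamma t\,r^{-b}).$$

**Definition 2.** Property $(P_n)$ holds if, for all $0<r\le1$ and $0<t\le r^b$, with probability at least $1-e^{-n}$ the oscillation of $T_r^\circ((0,y),(t,y'))$ over $|y|,|y'|\le e^n\sqrt{rt}$ is at most $S_n(r,t)$.

**Proposition 3.** *There is $n_0=n_0(\alpha,\gamma)$ such that $(P_n)$ holds for all $\delta>0$ and $n\ge n_0$. Moreover, if $\mu_r(t)$ is a median of $T_r(t)$, then for $t\le r^b$ and $n\ge n_0$,*
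$$\mathbb P\big(|T_r(t)-\mu_r(t)|>S_n(r,t)\big)\le e^{-n}.\tag{2.2}$$
*By scaling, both statements extend to all $r>0$.*

The proof is a downward induction on $n$. An event depending on a parameter $N$ holds *with overwhelming probability* (w.o.p.) if, for each $D$, it fails with probability at most $e^{-DN}$ once $N\ge N_0(D,\alpha,\gamma)$. The threshold must not depend on $\delta$. We may intersect $e^{CN}$ such events, and a Poisson variable of mean at most $1$ is at most $N$ w.o.p. The next two lemmas use the following hypothesis.

**Assumption A.** $(P_m)$ holds for all $m\ge N\log N$.

Taking $m=N\log N$ shows that, for given $r$ and $t\le r^b$, w.o.p.
$$\operatorname{osc}\{T_r^\circ((0,y),(t,y')):|y|,|y'|\le e^{10N}\sqrt{rt}\}\le NS_N(r,t).\tag{2.3}$$
Also, for $m\ge N\log N$ and large $N$, with probability at least $1-2e^{-m}$ we have for all $y,y'$
$$|T_r^\circ((0,y),(t,y'))-T_r(t)|\le S_m(r,t)+e^{-m/2}(|y|\vee|y'|)\sqrt{r/t}.\tag{2.4}$$
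Indeed, use $(P_{km})$ for the least integer $k\ge1$ whose window contains $y$ and $y'$. If $k\ge2$, the last term of (2.4) is at least $e^{km/4}r\ge S_{km}(r,t)$.

**Lemma 4.** *Under Assumption A, let $r\le1$, $t\le r^b$ and $S=S_N(r,t)$. W.o.p., every path of level $r$ from $(0,y)$ to $(t,y')$, with $|y|,|y'|\le e^{10N}\sqrt{rt}$, whose value is within $N^2S$ of the optimum, stays within $N^2\sqrt{tS}$ of its chord.*

*Proof.* For each dyadic interval of length $u=2^{-j}t$, apply (2.4) to both halves with $m_j=(j+1)N\log N$. W.o.p. all these bounds hold.

Suppose that at the ends of such an interval the path has positions bounded by $L=2e^{10N}\sqrt{rt}$. Let $d$ be the distance of its midpoint from the chord over this interval. The subpath is again within $N^2S$ of optimal. Comparing it with the best path through the midpoint of the chord gives
$$2d^2/u\le N^2S+4S_{m_j}(r,t)+4e^{-m_j/2}(L+d)\sqrt{2r/u}.$$
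The last term is at most $d^2/u+5r$, and $S_{m_j}\le(j+1)^{\gamma+10}NS$. Hence $d\le2N(j+1)^\gamma2^{-j/2}\sqrt{tS}$. The sum of these bounds over $j$ is at most $N^2\sqrt{tS}\le L/2$, and the claim follows by induction on $j$. ∎

Given $N$ and $r\in[e^{-N},1]$, call a point *heavy* if its weight exceeds $r$, and *light* otherwise. Set
$$\mathcal B=[0,1]\times[-e^N,e^N],\qquad\tau=r^bN^{-\gamma},\qquad Q=N^2r^{-2/\gamma}.\tag{2.5}$$
The multiples of $h=e^{-7N}$ are called *grid times*.

**Lemma 5.** *Under Assumption A, w.o.p. the following hold for every geodesic $\pi\subset\mathcal B$ of level $1$.*

1. *If $\pi$ has duration at most $\tau$, its heavy points cut it into at most $Q$ pieces.*
2. *If $\pi$ has duration $\tau$, it has a subpath between grid times, of duration at least $\tau/(2Q)$, which has no heavy point and stays within $N^8\sqrt{\tau r}$ of its chord.*
3. *In case 2, there is a set of points $q$, of area at least $\tau^{3/2}r^{1/2}/(9Q^{3/2})$, such that this subpath can be replaced by a path of level $r$ through $q$ at a loss of at most $rN^{12}$.*

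*Proof.* Between consecutive grid times, $\mathcal B$ contains on average at most $2he^Nr^{-\alpha}\le1$ heavy points. So w.o.p. each of these strips contains at most $N$ of them.

Let $W_j=1\wedge rN^{\gamma j}$, and consider a piece of $\pi$ whose interior weights are at most $W=W_{j+1}$. Between its first and last grid times it is a geodesic of level $W$. Since $S_N(W,\tau)\le2WN^{10}$, Lemma 4 keeps this part within $N^8\sqrt{\tau W}$ of its chord. Rounding the endpoints of the chord places it in one of $e^{CN}$ deterministic parallelograms of area at most $4N^8\tau^{3/2}W^{1/2}$. The mean number of points heavier than $W_j$ in such a parallelogram is at most
$$4N^{8-3\gamma/2}r^{\alpha-1/2}W_{j+1}^{1/2}W_j^{-\alpha}\le4N^{8-\gamma}\le1.$$
So the piece has at most $3N$ points heavier than $W_j$, and they cut it into at most $N^2$ pieces. We descend from level $1$ to level $r$ in at most $1+\log(1/r)/(\gamma\log N)$ steps. This proves 1. As $h\ll\tau/Q$, statement 2 follows from 1 and Lemma 4.

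For 3, take grid times $s_1<s_2$ with $u=s_2-s_1\in[\tau/(2Q),\tau]$. By Markov's inequality, w.o.p. at least half of the times $s$ in the middle third are such that (2.3) holds on both $[s_1,s]$ and $[s,s_2]$. At such a time, let $q$ be within $\sqrt{ur}$ of the chord. Passing through $q$ instead of $(s,\pi(s))$ changes each of the two terms $T_r^\circ$ by at most $2rN^{11}$. By (2.1), it raises the sum of the two costs by at most $3r$. These points $q$ have area at least $u^{3/2}r^{1/2}/3$. ∎

We now express the moments of an increment through the effect of one added weight. We work at level $1$ and fix $t\le1$ and $x>0$. For $a\in\{0,x\}$ and $p=(s,y)$ with $0<s<t$, set
$$L_a=T(O,(t,a)),\qquad\Delta_a(p)=L_a-T(O,p)-T(p,(t,a))\ge0,$$
$$\Phi(p)=T(p,(t,x))-T(p,(t,0)),\qquad H_x=L_x+\frac{x^2}{2t}-L_0.$$
Then $\Delta_0-\Delta_x=\Phi-(L_x-L_0)$. Adding the point $(p,w)$ increases $L_a$ by $g_a=(w-\Delta_a(p))_+$.

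By Lemma 1, passage values are locally maxima of finitely many quadratic functions of $y$. Thus $\Phi$ is locally Lipschitz in $y$, and $g_a$ is Lipschitz with compact support. Exchanging two geodesics at a crossing shows that $\Phi$ is nondecreasing in $y$. Define
$$\Lambda_x(w)=\int_0^t\!\!\int\mathbf 1\{\Delta_0\vee\Delta_x<w\}\,\partial_y\Phi\,dy\,ds\le2wt.$$

**Lemma 6.** *For every integer $k\ge1$,*
$$\mathbb EH_x^{2k}\le4k^2\int_0^x\!dx'\int_\delta^1\nu(dw)\,w\,\mathbb E\big[(|H_{x'}|+1)^{2k-2}\Lambda_{x'}(w)\big].$$

*Proof.* Take a geodesic to $(t,x)$, with Poisson points at times $s_1<\dots<s_l$ and slopes $v_0,\dots,v_l$. The function $x\mapsto H_x$ is locally Lipschitz. Where it is differentiable, summation by parts gives
$$\partial_xH_x=\frac xt-v_l=-\sum_{i=1}^l\frac{s_i}t(v_i-v_{i-1}).$$
By the Mecke formula, $\partial_yg_x(z;\omega-z)$ exists a.s. for every $z\in\omega$ with time in $(0,t)$. At the $i$-th point of the geodesic it equals $v_i-v_{i-1}$, as one sees by moving that vertex. At any other point $g_x$ takes its minimal value $0$, so the derivative vanishes. With $\varphi(u)=u^{2k}$, the Mecke formula gives, for a.e. $x$,
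$$\mathbb E[\varphi'(H_x)\partial_xH_x]=-\int\frac st\,\mathbb E[\varphi'(H_x+g_x-g_0)\,\partial_yg_x]\,dz.\tag{2.6}$$

The terms are absolutely integrable, locally uniformly in $x$. Indeed, by Lemma 1 the energy and the range of the geodesic have all moments, and a segment of duration $u$ has slope at most $(2\,\mathrm{energy}/u)^{1/2}$. Moreover, the sum of $|s-s'|^{-1/2}$ over pairs chosen among $0$, $t$ and the Poisson times in $[0,t]\times[-Y,Y]$ has $L^{3/2}$ norm $O(Y^2)$.

Write $g_x=g_0\wedge g_x+(g_x-g_0)_+$. The second term contributes to (2.6) the $y$-derivative of $\varphi(H_x+(g_x-g_0)_+)$, which integrates to zero. Integrating the first term by parts, we get
$$-\int\varphi'(H_x+g_x-g_0)\,\partial_yg_x\,dy=\int\varphi''(H_x+g_x-g_0)\,(g_0\wedge g_x)\,\partial_y\Phi\,dy,$$
because $g_x-g_0=\Delta_0-\Delta_x$ where $g_0\wedge g_x>0$. Now use $0\le g_a\le w\le1$ and integrate in $x$. ∎

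The ratio $\Lambda_x(w)/w$ plays the role of the lifetime of a weight $w$. We show that it is not much larger than $w^b$.

**Lemma 7.** *Let $n$ be large, assume $(P_m)$ for all $m\ge n+1$, and put $k=\lceil n\log n\rceil$. For $\delta<w\le1$,*
$$\mathbb E\big[(|H_x|+1)^{2k-2}\Lambda_x(w)\big]\le(\|H_x\|_{2k}+2)^{2k-2}\,w\,\min(2t,\ n^{31+\gamma/2}w^\beta).$$

*Proof.* Since $\Lambda_x(w)\le2wt$, we need only prove the second bound, and only for $w\le1/10$. Take $N=k\log(e/w)$ and $r=wN^{-12}$, with $\tau,Q$ as in (2.5). Write $G=(|H_x|+1)^{2k-2}$ and $\bar G=(\|H_x\|_{2k}+2)^{2k-2}$.

The conclusions of Lemma 4, at level $1$ and time $t$, and of Lemma 5 fail with probability at most $e^{-3N}\le w^{3k}$. By Hölder's inequality this event contributes at most $2w^4\bar G$. We work on its complement.

For $c\in\mathbb R$, call $p$ a *tie* if $\Phi(p)=c$ and $\Delta_0(p)\vee\Delta_x(p)<w$. Let $A_c$ be the set of times of ties. By monotonicity of $\Phi$,
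$$\Lambda_x(w)=\int|A_c|\,dc,$$
and $A_c$ is empty unless $|L_x-L_0-c|<w$. We discard the countably many $c$ that are values of $\Phi$ at Poisson points. Then a tie $p$ is not a Poisson point. Geodesics from $p$ to $(t,0)$ and to $(t,x)$ share no Poisson point, since a shared point $p'$ has $\Phi(p')=\Phi(p)$.

Let $V_c=L_0\vee(L_x-c)$. Call a Poisson point *pivotal* if its removal lowers $V_c$ by more than $3w$. Call it *late* if it is pivotal, fewer than $Q$ pivotal points come after it, and $|L_x-L_0-c|\le2w$. In every configuration,
$$\int\#\{\text{late points}\}\,dc\le8wQ.\tag{2.7}$$

Let $p$ be a tie at a time $s>\tau$. By Lemma 4, a geodesic from $O$ to $p$ lies in $\mathcal B$. Apply Lemma 5 to its part over $[s-\tau,s]$, and let $q$ be one of the detour points. We claim that $z=(q,w')$ is late in $\omega+z$ whenever $w'\in(5w,1]$.

Follow the detour through $z$ to $p$, and continue along either geodesic from $p$. In $\omega+z$ both paths have value greater than $V_c(\omega)+w'-2w$, after subtracting $c$ for the one ending at $(t,x)$. On the other hand $V_c(\omega+z)\le V_c(\omega)+w'$. Hence $z$ is pivotal, and $|L_x-L_0-c|\le2w$ in $\omega+z$. A point missed by one of these two paths is not pivotal, and neither is a light point. So the pivotal points after $z$ are heavy points of the path between $q$ and $p$, and there are fewer than $Q$ of them. The claim follows.

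Divide $(0,t)$ into intervals of length $\tau$. Choose a tie in each interval that has one, omitting the first interval. There are at least $|A_c|/\tau-1$ chosen ties, and any $q$ serves at most two of them. Since $\nu((5w,1])\ge w^{-\alpha}/C$,
$$|A_c|\le\tau+\frac{Cw^\alpha Q^{3/2}}{\sqrt{\tau r}}\int\mathbf 1\{z\text{ is late in }\omega+z\}\,dz.$$
Multiply by $G(\omega)\le(|H_x(\omega+z)|+2)^{2k-2}$, integrate over $c$, and apply the Mecke formula and (2.7). We obtain
$$\mathbb E[G\Lambda_x(w)]\le\bar G\Big(2w^4+2w\tau+\frac{Cw^{1+\alpha}Q^{5/2}}{\sqrt{\tau r}}\Big)\le C\bar G\,N^{30+\gamma/2}w^{1+b-5/\gamma},\tag{2.8}$$
where we used $\alpha-(1+b)/2=b$. For large $n$, uniformly in $w$, we have $CN^{30+\gamma/2}\le n^{31+\gamma/2}w^{-1/\gamma}$. ∎

*Proof of Proposition 3.*

*Step 1: start of the induction.* For fixed $\delta$, $(P_n)$ holds for all large $n$. Indeed, $X\le n^2$ with probability at least $1-e^{-4n}$, and then $0\le T^\circ\le2n^4$ for endpoints in $[-1,1]$, by Lemma 1. Shear invariance and a union bound extend this to $[-e^n,e^n]$. If $r>\delta$, then $S_n\ge\delta n^{10}\ge2n^4$. If $r\le\delta$, then $T_r^\circ=0$.

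It therefore suffices to assume $(P_m)$ for $m\ge n+1$ and to deduce $(P_n)$ and (2.2), for $n\ge n_0(\alpha,\gamma)$. By scaling we may take the level to be $1$.

*Step 2: increments.* Put $Z=1+n^\gamma t$, $\ell=n^7\sqrt{tZ}$, $x=3\ell$ and $M=\sup_{0<x'\le x}\|H_{x'}\|_{2k}<\infty$. Lemmas 6 and 7 give $M^{2k}\le4k^2\sigma^2x(M+2)^{2k-2}$, where
$$\sigma^2=\int_0^\infty w^2\min(2t,\ n^{31+\gamma/2}w^\beta)\,\nu(dw)\le n^{32+\gamma\kappa/2}\,t^{1-\kappa}.\tag{2.9}$$
Here the integral is split where the two entries of the minimum agree. It converges at infinity because $\alpha>2$, and at zero because $\beta>\alpha-2$. Consequently
$$\sigma^2x\le n^{40-3\gamma(1-\kappa)/2}Z^2\le Z^2.$$
If $M\ge4k$, then $(M+2)^{2k-2}\le eM^{2k-2}$. So in all cases $M\le4kZ$, and Markov's inequality gives $|H_x|\le4ekZ$ w.o.p., with parameter $n$.

*Step 3: one point.* Let $U$ be the best value from $O$ to $(t,0)$ among paths within $\ell$ of the chord. Define $U'$ likewise from $(0,x)$ to $(t,x)$. These variables are independent and have the same law. By Lemma 4 they equal the unrestricted values w.o.p.

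By reflection, $T((0,x),(t,x))-T^\circ(O,(t,x))$ has the law of $-H_x$. Hence $|U-U'|\le8ekZ$ w.o.p. The symmetrization inequality now gives, w.o.p.,
$$|T(t)-\mu_1(t)|\le n^2Z.\tag{2.10}$$
This proves (2.2).

*Step 4: all endpoints.* Take $N=2n$ and $r=N^{-12}$ in (2.5), so that $Q\le N^3$ and $NS_N(r,\tau)\le1$. By Lemma 4, w.o.p. all geodesics with endpoints in the window $[-e^n\sqrt t,e^n\sqrt t]$ lie in $\mathcal B$.

If $t\le\tau$, Lemma 5 gives $T_r\le T\le T_r+Q$ for these endpoints. By (2.3) the oscillation is at most $Q+1$.

If $t>\tau$, apply the same two bounds to the first or last stretch of duration $\tau$ of a geodesic. They show that moving one endpoint by at most $e^{-2N}$ changes $T^\circ$ by at most $Q+3$. By shear invariance, (2.10) holds w.o.p. for $T^\circ$ at all pairs of endpoints in a mesh of that size. The oscillation is thus at most $2n^2Z+4(Q+3)\le S_n(1,t)$. ∎

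Assumption A now holds for all large $N$. Next we remove the upper truncation.

**Corollary 8.** *For all $K,\epsilon>0$ there is $L$ such that, for every $\delta\le1$, the following has probability at least $1-\epsilon$: every path of level $\infty$ from $O$ to the line $s=1$, of value at least $\mathcal T^\delta-K$, stays in $|y|\le L$ and uses only weights at most $L$. Moreover, the families*
$$\mathcal T^\delta-\operatorname{med}\mathcal T^\delta,\qquad\mathcal T_*^\delta-\mathcal T^\delta,\qquad\mathcal T^\delta-T(1)$$
*are tight.*

*Proof.* Take $j_0$ large, $j\ge j_0$, $R=2^j$, $N=j$ and $S=S_N(R,1)\le2Rj^{10}$. By (2.4), w.o.p.
$$T_R(O,(1,x))\le T_R(1)+2NS-x^2/4\qquad\text{for all }x.$$
A path as in the statement with weights at most $R$ therefore ends at a point with $x^2\le12NS$, and it is within $3NS$ of optimal at level $R$. By Lemma 4 it stays in $|y|\le j^92^{j/2}$.

This strip contains a weight above $2^{j-1}$ with probability at most $Cj^92^{j(1/2-\alpha)}$. All the failure probabilities are summable in $j$. Considering the least $j\ge j_0$ for which $2^j$ bounds the weights of the path proves the first assertion.

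On this event the suprema are attained at level $L$ inside $|y|\le L$. Tightness of the first two families follows from Proposition 3. The third is bounded by $L$ times the number of points of weight above $1$ in the strip. ∎

## 3. Sensitivity to the smallest weights

Call a point *small* if its weight lies in $(\delta,2\delta]$. Let $\mathcal F$ be the $\sigma$-field generated by the points of weight above $2\delta$. A hat denotes a quantity computed after the small points have been replaced by an independent copy.

**Theorem 9.** *Let $7/2<\alpha<5$. The following statements hold for $\mathcal T^\delta$ and for $\mathcal T_*^\delta$.*

1. *The family $(\mathcal T^\delta-\operatorname{med}\mathcal T^\delta)_{\delta\le1}$ is tight.*
2. *There is $c>0$ such that $\mathbb P(|\mathcal T^\delta-\widehat{\mathcal T}^\delta|>c)\ge c$ for all $\delta\le1/4$.*
3. *There are no $\delta_n\downarrow0$ and constants $c_n$ for which $\mathcal T^{\delta_n}-c_n$ converges in probability. In every limit in law of $(\mathcal P,\mathcal T^{\delta_n}-c_n)$, the second component is not a function of the first.*

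**Remark 10.** Consider Pareto weights on $[1,\infty)$ at unit density, over a long time $t$. The theorem says that the fluctuations have exact order $t^{3/(2\alpha-1)}$. It also says that no function of the points of weight above $2$ predicts the passage time with an error of smaller order.

We first treat the model of level $1$. Put $v_\delta(t)=\mathbb E\operatorname{Var}(T(t)\mid\mathcal F)$.

**Proposition 11.** *If $7/2<\alpha<5$, there is $c>0$ such that $v_\delta(t)\ge ct^{40}$ for all $\delta\le1/2$ and $t\le1$.*

*Proof.* We use the covariance identity for Poisson processes [16, Theorem 20.2]. Let $\rho$ be uniform on $[0,1]$. Obtain $\omega'$ from $\omega$ by keeping each small point with probability $\rho$, and adding independent small points with $1-\rho$ times their intensity. Write $D_\zeta F=F(\omega+\zeta)-F(\omega)$. If $F,G,DF,DG$ are square integrable, then
$$\mathbb E\operatorname{Cov}(F,G\mid\mathcal F)=\mathbb E\int_{\rm small}D_\zeta F(\omega)\,D_\zeta G(\omega')\,d\zeta.\tag{3.1}$$
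The same holds for the small points of a time slab, conditionally on everything else. Lemma 1 gives the required integrability in each application below. Given $\rho$, the pair $(\omega,\omega')$ is exchangeable and is independent over disjoint sets of $(s,y,w)$.

**Part 1: choice of scales.** We begin with the rough bound
$$v_\delta(t)\ge ct^3\delta^{35}.\tag{3.2}$$
With probability at least $1/2$ we have $X\le L:=C\delta^{-5}$. The geodesic then stays in $|y|\le L$ and has a straight stretch of duration $u=t/(2L^2)$. By (2.1), adding a small point in the middle third of this stretch, within $\sqrt{u\delta}/3$ of it, gains at least $\delta/2$.

Let $\mathcal N$ count the small points in $[0,t]\times[-2L,2L]$. The Mecke formula gives $\operatorname{Cov}(T(t),\mathcal N)\ge c\delta^{3/2-\alpha}u^{3/2}$, while $\operatorname{Var}\mathcal N\le4L\delta^{-\alpha}$. As $\mathcal N$ is independent of $\mathcal F$, the Cauchy–Schwarz inequality yields (3.2).

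Let $\theta(\delta)=\inf_{0<t\le1}t^{-40}v_\delta(t)$, and suppose that $\inf_\delta\theta(\delta)=0$. By (3.2), we can choose $\delta$ such that $\theta=\theta(\delta)$ is arbitrarily small and
$$\theta(\delta')\ge\theta/2\quad\text{for all }\delta'\in[\delta,1/2].\tag{3.3}$$
Choose $t$ with $v_\delta(t)\le2\theta t^{40}$ and put $r=\theta^{1/40}t$. Then $r\le t$ and $v_\delta(t)\le2r^{40}$. By (3.2), $r^{37}\ge c\delta^{35}$, so $r\ge2\delta$ once $\theta$ is small.

Since $\alpha>7/2$, we have $b>2$. We assume $\gamma$ was fixed so large that $\varepsilon:=1/\gamma<(b-2)/300$. Take $N=\log(1/r)$ in (2.5). For small $r$ we have $\tau\ge r^{b+\varepsilon}$ and $Q\le r^{-3\varepsilon}$. Put
$$\tau_1=r^{b+5\varepsilon},\qquad\eta=r^{1-5\varepsilon}.$$
A quantity is *negligible* if it is $O(r^D)$ for every $D$. From now on $T(\omega)$ denotes $T(t)$ in the configuration $\omega$. A *slab* is a time interval $J=[a,a+\tau_1]\subset[0,t]$ with $a\in\tau_1\mathbb Z$.

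**Part 2: resampling one slab.** Given $J$ and $\rho$, obtain $(\tilde\omega,\tilde\omega')$ by replacing the light points of $(\omega,\omega')$ in $J$ by an independent copy. We claim that w.o.p.
$$|T(\omega)-T(\tilde\omega)|\le\eta.\tag{3.4}$$

Consider the ends of $J$ and the times in $J$ of the heavy points of $\mathcal B$. W.o.p. there are at most $e^{7N}$ such times, and they are $e^{-N^2}$-separated. Condition on the heavy points, and apply Proposition 3 with $n=N^3$ to each pair of these times. W.o.p. the values of $T_r$ in $\omega$ and in $\tilde\omega$ differ by at most $4S_{N^3}(r,\tau)\le r^{1-\varepsilon}$, for all endpoints in $\mathcal B$ at these times.

By Lemmas 4 and 5, the geodesic of $\omega$ crosses $J$ in at most $Q$ light pieces with such endpoints. Replacing each by a geodesic of level $r$ in $\tilde\omega$ loses at most $Qr^{1-\varepsilon}\le\eta$. By symmetry, (3.4) follows.

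**Part 3: places where both geodesics can be pinned.** Let $Z_J$ be the set of pairs $z_i=(p_i,w_i)=(s_i,y_i,w_i)$, $i=1,2$, with
$$s_1\in a+[\tfrac15,\tfrac25]\tau_1,\quad s_2\in a+[\tfrac35,\tfrac45]\tau_1,\quad p_i\in\mathcal B,\quad w_i\in(10\eta,20\eta].$$
We write $\int_Z$ for $\sum_J\int_{Z_J}dz_1dz_2$. Set
$$\Gamma(\omega)=T(\omega)+w_1+w_2-T(\omega+z_1+z_2).$$
If $\Gamma(\omega)<10\eta$, every geodesic of $\omega+z_1+z_2$ uses both added points. Call the pair *clear* if no heavy point $(s,y,w)$ with $s_1<s<s_2$ lies within $N^8\sqrt{\tau w}$ of the segment $p_1p_2$. We show that
$$\int_Z\mathbb P(\text{clear},\ \Gamma(\omega)\le\eta)\ge t\,r^{-b+64\varepsilon}.\tag{3.5}$$

Cut the geodesic into $\lfloor t/\tau\rfloor$ stretches of duration $\tau$, and take in each the subpath given by Lemma 5(2). W.o.p. at most $2N^2$ heavy points $(s,y,w)$ lie within $3N^8\sqrt{\tau w}$ of the chord of this subpath. This follows from the parallelogram count in the proof of Lemma 5, applied to each of the at most $2N$ dyadic ranges of $w$; the means are at most $CN^{8-3\gamma/2}$.

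Keep the slabs that are covered by one of these subpaths and contain none of the corresponding heavy points. Since $\tau/(Q\tau_1)\ge r^{-\varepsilon}\gg N^2$, at least $t/(8Q\tau_1)$ slabs are kept.

In a kept slab, let $p_1$ and $p_2$ be within $\sqrt{r\tau_1}$ of the chord of the geodesic over $J$. The pair is clear. Suppose (2.3) holds on the three subintervals determined by $s_1,s_2$. Then rerouting through $p_1,p_2$ loses at most $6rN^{11}+30r\le\eta$, so $\Gamma(\omega)\le\eta$. The failure of (2.3) contributes negligibly to the integral. Hence the left side of (3.5) is at least
$$c\,\frac t{Q\tau_1}\,(\tau_1\sqrt{r\tau_1})^2\,\eta^{-2\alpha}\ge c\,t\,r^{-b+63\varepsilon},$$
which proves (3.5).

Next let $Y=T-\mathbb E[T\mid\mathcal F]$, viewed as a function of the configuration, and put
$$q(z_1,z_2)=\mathbb P(|Y(\omega)|>\eta/2)+\mathbb P(|Y(\omega+z_1+z_2)|>\eta/2).$$
Chebyshev's inequality gives $\mathbb P(|Y|>\eta/2)\le8r^{38}$. The number of pairs of heavy points in $\mathcal B$ has $L^2$ norm $O(r^{-12})$. By the Mecke formula and Cauchy–Schwarz, $\int_Zq\le r^6$.

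The configurations $\omega$ and $\omega'$ share all points that are not small. Therefore, for every $\rho$,
$$\mathbb P\big(\text{clear},\ \Gamma(\omega)\vee\Gamma(\omega')\le3\eta\mid\rho\big)\ge f(z_1,z_2):=\big(\mathbb P(\text{clear},\ \Gamma(\omega)\le\eta)-2q\big)_+.\tag{3.6}$$
The function $f$ does not depend on $\rho$. Since $t\ge r$, we have $\int_Zf\ge t\,r^{-b+65\varepsilon}$.

**Part 4: decoupling.** For a pair in $Z_J$, let $m=\mu_r(s_2-s_1)-e(p_1,p_2)$ and
$$F=T_r(p_1,p_2)-m,\qquad\mathcal O=\int_{\rm small}D_\zeta F(\omega)D_\zeta F(\omega')\,d\zeta\ge0.$$
By (3.1), shear invariance, scaling and (3.3),
$$\mathbb E\mathcal O=r^2v_{\delta/r}\big((s_2-s_1)r^{-b}\big)\ge\theta r^{2+201\varepsilon}.$$
Let $\mathcal G=\{\text{clear},\ \Gamma(\tilde\omega)\vee\Gamma(\tilde\omega')\le3\eta\}$. Given $\rho$, this event is independent of $\mathcal O$. So (3.6) gives
$$\int_Z\mathbb E[\mathcal O\mathbf 1_{\mathcal G}]\ge\theta t\,r^{2-b+266\varepsilon}.\tag{3.7}$$

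We must now pass from $\tilde\omega$ back to $\omega$. Let $T^\sharp$ be the best value of a path from $p_1$ to $p_2$ that uses a heavy point, and let $S=3rN^{11}$. Consider the events
$$B_1=\{T(\omega)>T(\tilde\omega)+\eta\},\qquad B_2=\{T(\omega+z_1+z_2)<T(\tilde\omega+z_1+z_2)-\eta\},$$
$$B_3=\{F\le-S\},\qquad B_4=\{\text{clear},\ T^\sharp\ge m-S\}.$$
For each $i$, $\int_Z\mathbb P(B_i)$ is negligible:

- For $B_1$ this is (3.4). For $B_2$ it follows from (3.4), the Mecke formula and Cauchy–Schwarz.
- For $B_3$ it follows from (2.2), which gives $|F|<S$ w.o.p.
- On $B_4\cap\{F<S\}$, take a path attaining $T^\sharp$, and let $W$ be the dyadic number such that its largest weight is in $(W/2,W]$. This path is within $2S$ of optimal at level $W$. By Lemma 4, outside an event of negligible probability its heaviest point contradicts clearness.

Negligible probability alone does not bound $\mathbb E[\mathcal O\mathbf 1_{B_i}]$, because we have no higher moments of $\mathcal O$ uniformly in $\delta$. We use instead that each $B_i$ is monotone in the small points of $\omega$ in $J$, when $\tilde\omega$ and the rest of $\omega$ are fixed. For such an event $B$, define
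$$F_B=\begin{cases}(F+1)_+\mathbf 1_B+(F+1)\wedge0&\text{if $B$ is increasing},\\ ((F-1)\wedge0)\mathbf 1_B+(F-1)_+&\text{if $B$ is decreasing}.\end{cases}$$
As $F$ is increasing, in both cases $\mathbf 1_BD_\zeta F\le D_\zeta F_B$ for every small $\zeta$ in $J$. Thus (3.1), applied in $J$, gives
$$\mathbb E[\mathcal O\mathbf 1_B]\le\|F\|_2\|F_B\|_2\le C\,\mathbb P(B)^{1/4}+C\|(|F|-1)_+\|_2.$$
Here we used (2.2), which also shows that the last term is negligible. The total mass of $\int_Z$ is $O(r^{-12})$, so by Hölder's inequality $\int_Z\mathbb E[\mathcal O\mathbf 1_{B_i}]$ is negligible. The same is true of the events $B_i'$ defined with $\omega'$ and $\tilde\omega'$.

On $\mathcal G$, outside these eight events, we have $\Gamma\le5\eta$ and $T^\sharp<T_r(p_1,p_2)$ in both $\omega$ and $\omega'$. Hence the following event $\mathcal S$ occurs: $z_1$ and $z_2$ are consecutive heavy points of the geodesic, both in $\omega+z_1+z_2$ and in $\omega'+z_1+z_2$. Since $\theta t\ge r^{40}$, the negligible terms are absorbed in (3.7), and
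$$\int_Z\mathbb E[\mathcal O\mathbf 1_{\mathcal S}]\ge\tfrac12\theta t\,r^{2-b+266\varepsilon}.\tag{3.8}$$

**Part 5: conclusion.** The geodesic is a.s. unique, because $\nu$ has no atoms. If $z_1,z_2$ are consecutive heavy points on it, then $D_\zeta T\ge D_\zeta T_r(p_1,p_2)$ for every small $\zeta$. The right side vanishes unless $\zeta$ has time in $(s_1,s_2)$, and these intervals are disjoint for different pairs.

Sum over the pairs that are consecutive on the geodesics of both $\omega$ and $\omega'$. By (3.1), the Mecke formula and (3.8),
$$2\theta t\ge v_\delta(t)=\mathbb E\int_{\rm small}D_\zeta T(\omega)D_\zeta T(\omega')\,d\zeta\ge\tfrac12\theta t\,r^{2-b+266\varepsilon}.$$
The exponent of $r$ is negative and $r$ is arbitrarily small. This is a contradiction. ∎

*Proof of Theorem 9.* Statement 1 is contained in Corollary 8. For statement 2 we extend Proposition 11, first to unbounded weights and then to a free endpoint.

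*Step 1.* By Proposition 11, $T(1)-\widehat T(1)$ has second moment bounded below. By (2.2), its fourth moment is bounded above. The Paley–Zygmund inequality gives $c_1>0$ such that $\mathbb P(|T(1)-\widehat T(1)|>c_1)\ge c_1$ for all $\delta\le1/2$.

By Corollary 8 there is $L$, independent of $\delta$, such that with probability at least $c_1/2$ this event occurs together with the following one: in each of the two configurations, every path from $O$ to $(1,0)$ whose value reaches the optimum of level $1$ stays in $|y|\le L$.

Now delete the points of weight above $1$ in $[0,1]\times[-L,L]$. On the event just described, this turns $\mathcal T^\delta$ into $T(1)$ and $\widehat{\mathcal T}^\delta$ into $\widehat T(1)$. The law after deletion is the original law conditioned on an event of probability $e^{-2L}$. Hence
$$\mathbb P(|\mathcal T^\delta-\widehat{\mathcal T}^\delta|>c_1)\ge c_2:=c_1e^{-2L}/2\qquad(\delta\le1/2).$$

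*Step 2.* Let $\delta\le1/4$ and $p\in[\frac13,\frac23]\times[-1,1]$. Put
$$U_1=T_\infty(O,p),\qquad U_2=\sup_xT_\infty(p,(1,x)).$$
By Step 1, shear invariance and scaling, $|U_1-\widehat U_1|>c_1/2$ with probability at least $c_2$. This difference is symmetric and independent of $U_2-\widehat U_2$. So the sum of the two differences exceeds $c_1/2$ in modulus with probability at least $c_2/2$.

The nonnegative variable $\mathcal T_*^\delta-U_1-U_2$ is tight, uniformly in $\delta$ and $p$. Indeed, on the event of Corollary 8 it is at most
$$(\mathcal T_*^\delta-\mathcal T^\delta)+\big(T_L(1)-T_L(O,p)-T_L(p,(1,0))\big).$$
The second bracket is at most $3$ plus two oscillations controlled by Proposition 3.

Choose $K\ge1$ such that, with probability at least $1-c_2/4$, this variable is at most $K$ in both configurations. Adding a point $z=(p,w)$ with $w>K$ then makes the two optimal values equal to $U_1+w+U_2$ and $\widehat U_1+w+\widehat U_2$.

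Let $\mathcal N$ count the points of $\mathcal P$ in this range of $z$. It is a Poisson variable whose mean does not depend on $\delta$. The Mecke formula gives
$$\mathbb E\big[\mathcal N\,\mathbf 1\{|\mathcal T_*^\delta-\widehat{\mathcal T}_*^\delta|>c_1/2\}\big]\ge\tfrac14c_2\,\mathbb E\mathcal N.$$
The Cauchy–Schwarz inequality completes the proof of statement 2.

*Step 3.* Suppose that $\mathcal T^{\delta_n}-c_n\to Y$ in probability. Then $Y$ is a function of $\mathcal P$. It is therefore a limit in probability of variables $Y_n$ that depend only on the points of weight above $2\delta_n$. Resampling the small points preserves both $Y_n$ and the law of the configuration. So $\mathcal T^{\delta_n}-c_n-Y_n$ and $\widehat{\mathcal T}^{\delta_n}-c_n-Y_n$ both tend to $0$ in probability, which contradicts statement 2.

Finally, suppose that $(\mathcal P,\mathcal T^{\delta_n}-c_n)$ converges in law to $(\mathcal P,\psi(\mathcal P))$. Approximating $\psi$ in probability by continuous functions shows that $\mathcal T^{\delta_n}-c_n\to\psi(\mathcal P)$ in probability, which has just been excluded. The same arguments apply to $\mathcal T_*^\delta$. ∎
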